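\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title{Murphy's law for automorphisms of rational surfaces with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Automorphisms of rational surfaces with positive entropy may be rigid, and they may move in families of large dimension. We prove that their moduli are as complicated as arbitrary schemes. Locally, and up to a product with an affine space, every scheme of finite type over $\Q$ is the base of a universal family of such automorphisms, all minimal and no two birationally conjugate. This determines exactly which singularity types occur on their deformation spaces. It also shows that every variety over $\overline{\Q}$ is stably birational to the base of a universal family, and that the absolute Galois group acts faithfully on these families.
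\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $f$ be an automorphism of a smooth complex projective surface $X$. Its topological entropy is the logarithm of the spectral radius of its action on cohomology \cite{Gro,Yo}. If the entropy is positive, then $X$ is birational to an abelian surface, a K3 surface, an Enriques surface or the plane \cite{Ca}. In the first three cases, period maps reduce the deformation theory of $f$ on the minimal model to linear algebra. In the rational case, $X$ is a blowup of $\PP^2$ \cite{Na} and has no nonzero vector field \cite{Ha}, but no general description of the pairs $(X,f)$ is available.

\medskip

Much of what is known comes from constructions. Infinite sequences of examples are due to McMullen \cite{Mc} and to Bedford and Kim \cite{BK1}, and Uehara determined the possible entropies \cite{Ue}. Families with arbitrarily many parameters appear in \cite{BK2} and arise from the groups studied by Blanc \cite{Bl}. A family without periodic curves was found by Lesieutre \cite{Le}.

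D\'eserti and Grivaux \cite{DG} introduced deformation theory into the subject in order to count parameters. Grivaux \cite{Gr} then constructed the universal deformation space $\Def(X,f)$ of a pair, computed its tangent space in many cases and exhibited rigid automorphisms. He also observed that singular deformation spaces can arise by blowing up a degenerate fixed point. Such singularities are created by the choice of model. The intrinsic problem concerns \emph{minimal} pairs, those for which no $(-1)$-curve is periodic. We know of no earlier minimal pair of positive entropy on a rational surface whose deformation space was shown to be singular.

\medskip

The aim of this paper is to find out which spaces occur as moduli of these automorphisms. The answer is a universality theorem in the sense of Mn\"ev \cite{Mn} and Vakil \cite{Va}.

\begin{theorem}\label{main}
Let $Z$ be a scheme of finite type over $\Q$ and let $z$ be a complex point of $Z$. There exist an integer $k$, an open subscheme $U$ of $Z\times\A^k$ with a complex point above $z$, and a smooth projective family over $U$ of blowups of $\PP^2$ equipped with an automorphism, whose fibers $(X_t,f_t)$, $t\in U(\C)$, have the following properties.
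\begin{itemize}
\item[(i)] Each pair $(X_t,f_t)$ is minimal and has positive entropy.
\item[(ii)] The family is universal at every point: $(U^{\mathrm{an}},t)\to\Def(X_t,f_t)$ is an isomorphism of germs of complex spaces.
\item[(iii)] If $t\neq t'$, then $f_t$ and $f_{t'}$ are not birationally conjugate.
\end{itemize}
\end{theorem}

The scheme $Z$ need not be reduced. Following \cite{Va}, we say that two germs have the same \emph{singularity type} if they become isomorphic after multiplication by smooth germs.

\begin{theorem}\label{murphy}
The singularity types of the spaces $\Def(X,f)$, with $X$ rational and $f$ of positive entropy, are exactly those of schemes of finite type over $\Q$ at their complex points. Each of them is realized by a minimal pair.
\end{theorem}

Thus $\Def(X,f)$ can have any number of components, can fail to be Cohen--Macaulay, and can be nowhere reduced. The last possibility shows that Grivaux's bound for the number of moduli, namely the dimension of the invariant part of $\mathrm H^1(X,\mathrm TX)$, can be strict along a whole component. Smooth factors cannot be avoided. Indeed $\Def(X,f)$ is a fixed locus in a smooth germ, so the number of equations it requires is at most its embedding dimension.

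Theorem \ref{main} also has global and arithmetic consequences.

\begin{theorem}\label{galois}
\begin{itemize}
\item[(i)] Every irreducible variety over $\overline\Q$ is stably birational to the base of a family of automorphisms of rational surfaces satisfying (i)--(iii) of Theorem \ref{main}.
\item[(ii)] For every number field $K$, there is a minimal pair $(X,f)$ over $K$, with $X$ rational and $f$ of positive entropy, no two of whose $[K:\Q]$ conjugates belong to the same smooth projective family of pairs over an irreducible complex variety.
\end{itemize}
\end{theorem}

Let us describe the strategy. Translations along suitable pencils of cubics fix the line at infinity pointwise and lift to a common rational surface. We show that a product $g_0$ of commutators of these translations is unusually tangent to the identity along that line precisely when the parameters of the pencils satisfy the equations of $Z$. We then blow up long chains of infinitely near points, so that $g_0$ lifts only when these equations hold.

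At this stage the pair is not minimal, and it may have unwanted deformations. The main step treats both defects together. The last curve of each chain is the line at infinity of another plane model of the surface, and we repeat the construction in that model. This gives automorphisms $g_1,\ldots,g_r$ which move the $(-1)$-curves left periodic by $g_0$. All the $g_j$ commute with an involution $\iota$. We prove that every deformation of the single automorphism $f=\iota g_0\cdots g_r$ is a deformation of each of its factors.

\medskip

Several ingredients are borrowed. Inertia groups of curves and their ramification filtration were considered by Gizatullin \cite{Gi}. Blanc \cite{Bl} used a common fixed curve to regularize several maps at once, and Lesieutre \cite{Le} combined automorphisms coming from different contractions of one surface. Periods of anticanonical surfaces go back to Looijenga \cite{Lo} and Sakai \cite{Sa}. The surfaces of \S\ref{stars} were suggested by the Weyl group actions of Noumi and Yamada \cite{NY}. We work in characteristic zero; unlike \cite{Va}, we make no claim over $\mathbb Z$.

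\section{Deformations of rational surface automorphisms}

\subsection{Fixed loci in the Kuranishi space}\label{kuranishi}

Let $X$ be a rational surface without nonzero vector fields. Its Kuranishi space $\Def(X)$ is smooth, with tangent space $\mathrm H^1(X,\mathrm TX)$, and carries a universal family $(X_t)$. We use the following known results.

\begin{itemize}
\item (\cite[\S2.2]{Gr}) An automorphism $g$ of $X$ extends in a unique way to a holomorphic family of isomorphisms $X_t\to X_{\widehat g(t)}$, where $\widehat g$ is an automorphism of the germ $\Def(X)$. These extensions are compatible with composition. The universal deformation space $\Def(X,g)$ is the possibly nonreduced fixed subspace of $\widehat g$.

\item (\cite[\S5.1]{DG}) Let $S_N$ be the smooth variety of ordered configurations of $N$ points of $\PP^2$, infinitely near points being allowed; $S_{N+1}\to S_N$ is the universal blowup. At each point $\xi$ of $S_N$, the Kodaira--Spencer map of this family is onto, and its kernel is the tangent space to the $\mathrm{PGL}_3$-orbit of $\xi$. The vector fields on $\mathrm{Bl}_\xi\PP^2$ form the Lie algebra of the stabilizer of $\xi$.
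\end{itemize}

\subsection{Automorphisms commuting with an involution}

\begin{lem}\label{invol}
Let $\iota$ be an involution of $X$ commuting with $g$. Then $\Def(X,\iota)$ is smooth and is preserved by $\widehat g$. If $-1$ is not an eigenvalue of $g$ on $\mathrm H^1(X,\mathrm TX)$, then $\Def(X,\iota g)$ is the fixed subspace of $\widehat g$ in $\Def(X,\iota)$.
\end{lem}

\begin{proof}
Choose coordinates in which $\widehat\iota(t,w)=(t,-w)$. Since $\widehat g$ preserves $\{w=0\}$, its $w$-component is $M(t,w)w$ for some matrix $M$. The equations of $\Def(X,\iota g)$ include $(M+\mathrm{Id})w=0$, and the assumption makes $M+\mathrm{Id}$ invertible.
\end{proof}

\begin{lem}\label{neat}
Given finitely many matrices $A_j$ in $\mathrm{GL}_n(\C)$, there is an integer $q\geq1$ such that no element of the group generated by the $A_j^q$ has eigenvalue $-1$. If the $A_j$ lie in $\mathrm{GL}_n(\mathbb Z)$, one can exclude all roots of unity other than $1$.
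\end{lem}

\begin{proof}
The ring generated by $1/2$ and the entries of the $A_j^{\pm1}$ has a finite residue field. Choose $q$ so that all $A_j^q$ reduce to the identity. Then $\det(A+\mathrm{Id})$ reduces to $2^n\neq0$ for every $A$ in the group. In the integral case, reduce modulo $3$. If a root of unity $\zeta$ is an eigenvalue, $(\zeta-1)/3$ is an algebraic integer whose conjugates have modulus less than $1$, so it vanishes.
\end{proof}

\section{Automorphisms fixing the line at infinity}\label{stars}

Let $(x,y)$ be affine coordinates on $\PP^2$ and let $L$ be the line at infinity. We put
\[
s=1/x,\qquad a=y/x,\qquad \iota(x,y)=(-x,-y),\qquad \Omega=dx\wedge dy=-s^{-3}ds\wedge da .
\]
Thus $L=\{s=0\}$ and $\iota(s,a)=(-s,a)$. An \emph{arc} is a germ of curve $a=\phi(s)$. To give its first $k$ infinitely near points is to give $\phi$ modulo $s^k$.

\subsection{Stars and their periods}

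To \emph{attach a link at} $b\in\C$ is to blow up the point $(s,a)=(0,b)$, and then the point where the strict transform of $\{a=b\}$ meets the exceptional curve. The two new curves $F_b$ and $G_b$ have equation $s=0$ in the charts $(s,(a-b)/s)$ and $(s,(a-b)/s^2)$. The second center is an isolated fixed point of $\iota$, and $\iota$ fixes $G_b$ pointwise.

\begin{defi}
A \emph{star} is a finite family of distinct pairs $(a_i,c_i)\in\C\times\C^*$, $i\in I$. We call $a_i$ the \emph{slope} and $c_i$ the \emph{residue} of the branch $i$. The surface $Y$ of the star is obtained by attaching one link at each slope, and then blowing up, for each $i$, the point $(a-a_i)/s^2=c_i$ of $G_{a_i}$. The last exceptional curves $E_i$ are the \emph{leaves}.
\end{defi}

In other words, we blow up the first three points of the arcs $y=a_ix+c_i/x$. The divisor of $\Omega$ on $Y$ is $-(3L+2\sum F_a+\sum G_a)$. Its support $C$ is a tree of rational curves. The components of $C$ and the leaves form a basis of $\Pic(Y)$.

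Let $\alpha_i$ be the class of a line minus the three total exceptional classes of the branch $i$. It is orthogonal to the components of $C$, and $\alpha_i\cdot E_k$ is $1$ if $i=k$ and $0$ otherwise. So the $\alpha_i$ form a basis of the lattice $\Lambda$ orthogonal to the components of $C$. We have $\alpha_i^2=-2$. For $i\neq k$, the product $\alpha_i\cdot\alpha_k$ is $1$ if $a_i\neq a_k$ and $-1$ if $a_i=a_k$. We regard $c=(c_i)$ as the linear form $\alpha_i\mapsto c_i$ on $\Lambda$.

\begin{lem}\label{period}
Let $\psi\colon Y\to Y'$ be an isomorphism between the surfaces of two stars which matches the divisors of $\Omega$, so that $\psi^*\Omega=\lambda\Omega$ with $\lambda\in\C^*$. Then $c'\circ\psi_*=\lambda c$.
\end{lem}

\begin{proof}
Since $\mathrm H^1(C)=0$, the group $\mathrm H_2(Y\setminus C)$ injects into $\mathrm H_2(Y)$. Glue the disc $\{y=a_ix,\ |x|\leq1\}$, the cylinder $\{y=a_ix+uc_i/x,\ |x|=1,\ 0\leq u\leq1\}$ and the closure of $\{y=a_ix+c_i/x,\ |x|\geq1\}$. This cycle avoids $C$, meets $E_i$ once and misses the other leaves, so it represents $\alpha_i$. Only the cylinder contributes to the integral of $\Omega$. The result is $\pm2\pi\mathrm i\,c_i$, with a sign independent of $i$.
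\end{proof}

\subsection{Tangency to the identity}

We use the Poisson bracket for which $\{x,y\}=1$, and write $\ad_H=\{H,\cdot\}$. For functions $\phi,\chi$ of $a$,
\begin{equation}\label{bracket}
\{s^p\phi,s^q\chi\}=s^{p+q+2}(q\phi'\chi-p\phi\chi').
\end{equation}
Let $g$ be a birational map which is a local isomorphism along $L$, away from finitely many slopes, and fixes $L$ pointwise. Let $k\geq3$. We say that $g$ has \emph{level} $k$ and \emph{Hamiltonian} $H$ if $H$ is a homogeneous rational function of $(x,y)$ of degree $2-k$, possibly zero, and
\[
g^*x=x+\{H,x\}+\cdots,\qquad g^*y=y+\{H,y\}+\cdots,
\]
where the dots are series of homogeneous terms of lower degree.

\begin{lem}\label{level}
\begin{itemize}
\item[(i)] The maps of level $k$ form a group, on which the Hamiltonian is additive.
\item[(ii)] If $g,g'$ have levels $k,k'$ and Hamiltonians $H,H'$, their commutator has level $k+k'$ and Hamiltonian $\pm\{H,H'\}$, the sign depending only on the convention for commutators.
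\item[(iii)] Away from the excluded slopes, a map of level $k$ and Hamiltonian $H$ sends the arc $\phi$ to an arc $\phi-(k-2)H(1,\phi(0))s^k+O(s^{k+1})$.
\end{itemize}
\end{lem}

\begin{proof}
The operator $g^*-\mathrm{Id}$ raises the $s$-adic valuation by at least $k$, and its leading part is $\ad_H$. This gives (i) and (ii). For (iii), use $g^*s=s+O(s^{k+1})$ and $\{H,a\}=-(k-2)H(1,a)s^k$.
\end{proof}

\subsection{A translation along a pencil of cubics}\label{translation}

Consider the polynomial $P=y^3-x^2y-2x$. The base points of the pencil of its level curves are those of the star
\[
(a_1,c_1)=(1,1),\qquad (a_2,c_2)=(-1,1),\qquad (a_3,c_3)=(0,-2).
\]
On the surface $R$ of this star, $P$ is a relatively minimal elliptic fibration. The leaves are sections, and the fiber at infinity is the polar divisor of $\Omega$. The other fibers are irreducible, because a line component would give a branch with zero residue.

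Let $\delta=\alpha_1+\alpha_2+\alpha_3$ be the class of a fiber. Put $\beta=\alpha_1-\alpha_2$ and
\begin{equation}\label{nil}
\mathsf n(v)=(v\cdot\beta)\delta-(v\cdot\delta)\beta .
\end{equation}
This operator is skew-symmetric, and $\mathsf n^2(v)=6(v\cdot\delta)\delta$. Let $\tau$ be the translation by $6(E_1-E_2)$. It is an automorphism of $R$ defined over $\Q$. The symmetry group of the dual graph of $C$ has order $6$, so $\tau$ preserves every component of $C$.

\begin{pro}\label{tau}
The map $\tau$ commutes with $\iota$, fixes $C$ pointwise and acts on $\Pic(R)$ as $\exp(2\mathsf n)$. There are an even integer $e\geq2$ and a constant $\gamma\neq0$ such that $\tau$ has level $3e+2$ and Hamiltonian $\gamma(y^3-x^2y)^{-e}$.
\end{pro}

\begin{proof}
The formula for $\tau_*$ is of a classical kind (compare \cite{CD}). The class $3(E_1-E_2)+\beta$ is orthogonal to $\Lambda$, so it is a combination of components of $C$. Restricting to the generic fiber, we see that $\tau_*v-v+2(v\cdot\delta)\beta$ is such a combination too. It is also orthogonal to these components, hence is a multiple of $\delta$. Therefore $\exp(-2\mathsf n)\tau_*$ is an isometry of the form $v\mapsto v+l(v)\delta$, which forces $l=0$. In particular $\tau\neq\mathrm{id}$.

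The map $\theta(x,y)=(\mathrm ix,-\mathrm iy)$ preserves $\Omega$, multiplies $P$ by $\mathrm i$ and exchanges $E_1$ and $E_2$. Hence $\theta\tau\theta^{-1}=\tau^{-1}$, and $\tau$ commutes with $\theta^2=\iota$.

Put $\sigma=1/P$ and $\eta=\ad_{\log P}$. The vector field $\eta$ is $\theta$-invariant and tangent to the fibers. It is holomorphic near $C$, because $dP/P$ has logarithmic poles on $C$ and the Poisson tensor vanishes there. The curve $G_1$ has multiplicity one in the fiber, so $\eta$ has no zero on the affine line $G_1\setminus F_1$, and its flow is simply transitive on this line. Both $E_1$ and $\tau(E_1)$ meet this line. By the implicit function theorem, there is a unique holomorphic germ $\varepsilon(\sigma)$ such that $\exp(\varepsilon(\sigma)\eta)$ maps $E_1$ to $\tau(E_1)$. This map is a translation on each smooth fiber, so it equals $\tau$ near $C$.

By uniqueness, $\theta\tau\theta^{-1}=\tau^{-1}$ gives $\varepsilon(\mathrm i\sigma)=-\varepsilon(\sigma)$. Thus $\varepsilon$ vanishes at $0$ to a finite order $e\equiv2\pmod4$. It follows that $\tau$ fixes $C$ pointwise and is the time-one map of a Hamiltonian $\gamma P^{-e}+O(P^{-e-1})$ with $\gamma\neq0$.
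\end{proof}

For the rest of the paper we write $3e+2=2\nu$; thus $\nu\geq4$.

\medskip

A \emph{triangle} $\Delta$ in a star is an ordered triple of branches with distinct slopes. It defines classes $\delta_\Delta,\beta_\Delta$ and an operator $\mathsf n_\Delta$ by the formulas above. It is \emph{balanced} if $c(\delta_\Delta)=c(\beta_\Delta)=0$, that is, if its residues are $(\kappa,\kappa,-2\kappa)$ for some $\kappa$, called its \emph{weight}.

A linear map multiplies residues by its determinant. So a balanced triangle is the image of the star of $R$ under a linear map $M$ of determinant $\kappa$, unique up to sign. We put $\tau_\Delta=M\tau M^{-1}$. The sign is irrelevant, so $\tau_\Delta$ depends algebraically, over $\Q$, on the slopes and the weight. It has level $2\nu$. By homogeneity its Hamiltonian is
\begin{equation}\label{ham}
\kappa^\nu\,\gamma'\prod_{i\in\Delta}(y-a_ix)^{-e},
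\end{equation}
where $\gamma'\neq0$ depends only on the three slopes.

The map $\tau_\Delta$ fixes pointwise the curves $G_a$ attached to the slopes of $\Delta$. By Lemma \ref{level}, it preserves the branches with other slopes. Hence \emph{$\tau_\Delta$ is an automorphism of the surface $Y$ of the whole star}, and it acts on $\Pic(Y)$ as $\exp(2\mathsf n_\Delta)$. The construction works in families of stars in which $\Delta$ stays balanced.

\subsection{Two types of stars}\label{types}

We use the following stars, each with a fixed list of triangles.
\begin{itemize}
\item \emph{Type I.} There are six distinct slopes $a_1,\ldots,a_6$. The branches are partitioned into triangles $\Delta_0,\ldots,\Delta_n$ with slopes $(a_1,a_2,a_3)$ and one triangle $\Delta'$ with slopes $(a_4,a_5,a_6)$.
\item \emph{Type II.} There are $25$ branches with distinct nonzero slopes, divided into five blocks of five. A block numbered $1,\ldots,5$ carries the two triangles $(1,2,5)$ and $(3,4,5)$.
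\end{itemize}
Such a star is \emph{balanced} if all its listed triangles are.

In both cases the classes $\delta_\Delta,\beta_\Delta$ are linearly independent. Let $\Pi\subset\Lambda_\Q$ be their span; its dimension is even and at least $4$. Two different classes $\delta_\Delta$ have intersection number $3$, $6$ or $9$. By the Hodge index theorem, $\Pi$ is nondegenerate with exactly one positive direction. Intersection with the leaves gives pairwise distinct nonzero linear forms on $\Pi$.

Let $\Gamma$ be the free group on the listed triangles, and let $\Gamma=\Gamma^{(1)}\supset\Gamma^{(2)}\supset\cdots$ be its lower central series. It acts on $\Pic(Y)$ through the $\exp(2\mathsf n_\Delta)$, and trivially on $\Pi^\perp$. If the star is balanced, $\Gamma$ acts on $Y$ through the $\tau_\Delta$, and the elements of $\Gamma^{(k)}$ have level $2\nu k$. We call a word \emph{regular} if none of its eigenvalues on $\Pi$ is a root of unity.

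\begin{lem}\label{regular}
Every coset of $\Gamma^{(k)}$ in $\Gamma$ contains a regular word.
\end{lem}

\begin{proof}
Consider a nonzero subspace of $\Pi_{\mathbb R}$ stable under all the $\mathsf n_\Delta$. Some $\mathsf n_\Delta$ is nonzero on it, so it contains $\delta_\Delta$ by (\ref{nil}). As different classes $\delta_\Delta$ are never orthogonal, it then contains every $\delta_\Delta$ and every $\beta_\Delta$. Hence the connected group generated by the $\exp(\mathbb R\mathsf n_\Delta)$ is irreducible. A connected Lie subgroup of a Lorentz group which acts irreducibly is the whole identity component \cite[Th.~1.1]{DO}. So the image of $\Gamma$ is Zariski dense in $\mathrm{SO}(\Pi)$.

This algebraic group is perfect, so each coset of $\Gamma^{(k)}$ is Zariski dense as well. Only finitely many roots of unity can be eigenvalues of a rational matrix of given size. Avoiding them is a Zariski open condition on $\mathrm{SO}(\Pi)$, nonempty because $\dim\Pi$ is even.
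\end{proof}

The space $\C^I$ of linear forms on $\Lambda$ splits as $W\oplus W'$, where
\[
W=\{(v\cdot\alpha_i)_{i\in I}:v\in\Pi_\C\},\qquad W'=\{c:c_{|\Pi}=0\}.
\]
A star is balanced if and only if $c\in W'$. For a regular word $g$, the operator $A\colon c\mapsto c\circ g_*^{-1}$ satisfies
\begin{equation}\label{kerim}
\ker(A-\mathrm{Id})=W',\qquad \mathrm{im}(A-\mathrm{Id})=W .
\end{equation}

\begin{defi}
A balanced star of type II is \emph{transverse} if the five vectors $(c_i)$, $(a_i^{-1})$, $(1)$, $(a_i)$, $(a_i^2)$ of $\C^{25}$ are linearly independent modulo $W$.
\end{defi}

\begin{lem}\label{transverse}
A general balanced star of type II is transverse.
\end{lem}

\begin{proof}
The space $W$ is spanned by the vectors $\mathbf 1-\mathbf 1_\Delta$ and $\mathbf 1_{\{i\}}-\mathbf 1_{\{k\}}$, where $\Delta=(i,k,l)$ runs over the ten triangles. Suppose that a combination of them is constant on each block. The coefficients of the vectors of the second kind must vanish. If $u,u'$ are the remaining coefficients of the two triangles of a block, then $u=u'=u+u'$, so $u=u'=0$. Thus $W$ contains no nonzero vector which is constant on each block.

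Specialize the slopes to five distinct nonzero values, one per block. By Vandermonde, the last four vectors are then independent modulo $W$. They remain so for general slopes. Since $W'$ is a five-dimensional complement of $W$, a general $c\in W'$ completes them to a basis of $\C^{25}/W$.
\end{proof}

\section{How to encode equations in a product of commutators?}\label{encode}

Fix $r\geq2$ polynomials $h_1,\ldots,h_r\in\mathbb Z[z_1,\ldots,z_n]$ of degree at most $d$, and put $D=2(d+r)$. Consider a balanced star of type I with weights $\kappa_0=1,\kappa_1,\ldots,\kappa_n$ and $\kappa'$. By (\ref{ham}), the Hamiltonians of $\tau_{\Delta_k}$ and $\tau_{\Delta'}$ are $\kappa_k^\nu\Phi$ and $\kappa'^{\,\nu}\Psi$, where $\Phi$ and $\Psi$ do not depend on the weights. Set
\[
\Theta_l=\ad_\Phi^{\,d+l-1}\,\ad_\Psi^{\,D-d-l}\,\Phi,\qquad 1\leq l\leq r .
\]

\begin{lem}\label{indep}
The functions $\Theta_1(1,a),\ldots,\Theta_r(1,a)$ are linearly independent.
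\end{lem}

\begin{proof}
Write $\Phi=s^{3e}\phi(a)$ and $\Psi=s^{3e}\psi(a)$. At $a_1$, the function $\phi$ has a pole of order $e$, while $\psi$ is regular and nonzero. Let $\chi$ have a pole of order $p>0$ at $a_1$, and apply (\ref{bracket}) to $s^q\chi$.
\begin{itemize}
\item The operator $\ad_\Psi$ changes $(q,p)$ into $(q+3e+2,\,p+1)$. It increases $q-3p$ by $3e-1$.
\item If $q\neq3p$, the operator $\ad_\Phi$ changes $(q,p)$ into $(q+3e+2,\,p+e+1)$. It decreases $q-3p$ by $1$.
\end{itemize}
We start from $q-3p=0$. Since $D-d-l>d+l-1$, this quantity is positive whenever $\ad_\Phi$ is applied. Hence $\Theta_l(1,a)$ has a pole of order $e+(D-d-l)+(e+1)(d+l-1)$ at $a_1$. These orders are pairwise distinct.
\end{proof}

Take the iterated commutator modeled on $\Theta_l$, with $\tau_{\Delta'}$ in place of each $\Psi$ and with $\tau_{\Delta_{k_1}},\ldots,\tau_{\Delta_{k_{d+l}}}$ in place of the $d+l$ occurrences of $\Phi$. By Lemma \ref{level}, it has level $2\nu D$ and Hamiltonian
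\[
\pm(\kappa_{k_1}\cdots\kappa_{k_{d+l}})^\nu\,\kappa'^{\,\nu(D-d-l)}\,\Theta_l .
\]
Because $\kappa_0=1$, every monomial of degree at most $d$ in $\kappa_1^\nu,\ldots,\kappa_n^\nu$ occurs in this way. We multiply integer powers of these commutators, as prescribed by the coefficients of the $h_l$. We then make the product regular by Lemma \ref{regular}, using an element of $\Gamma^{(D+1)}$, which does not change the Hamiltonian. This proves:

\begin{pro}\label{word}
There is a regular word $g_0$ which, for every balanced star of type I with $\kappa_0=1$, has level $2\nu D$ and Hamiltonian
\begin{equation}\label{H}
H=\sum_{l=1}^r\kappa'^{\,\nu(D-d-l)}\,h_l(\kappa_1^\nu,\ldots,\kappa_n^\nu)\,\Theta_l .
\end{equation}
\end{pro}

\section{Rational surfaces with several lines at infinity}\label{surfaces}

We keep the notation of \S\ref{encode} and put $m=\nu D-1$, so that $g_0$ has level $2m+2$.

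\subsection{First step: the blowups}

We perform the following operations on $\PP^2$.
\begin{itemize}
\item Blow up the point $o$ of $L$ with slope $\infty$.
\item Blow up a star of type I, called star $0$. We normalize it by requiring that $a_1=1$, $a_2=-1$, and that the first residue of $\Delta_0$ is $1$.
\item For $1\leq j\leq r$, attach a chain of $m$ links as follows. Start from $a^{(0)}=a$. For $0\leq l\leq m-1$, attach a link at $a^{(l)}=b_{j,l}$, and define the next chart $(s,a^{(l+1)})$ by
\begin{equation}\label{fraction}
a^{(l)}=b_{j,l}+s^2/a^{(l+1)} .
\end{equation}
The $b_{j,0}$ are distinct from one another and from the slopes of star $0$, and $b_{j,l}\neq0$ for $l\geq1$. Let $L_j$ be the last curve of the chain. It is $\{s=0\}$ in the chart $(s,a^{(m)})$, and it meets the previous curve at $a^{(m)}=0$.
\item For $1\leq j\leq r$, blow up a star of type II on $L_j$ in the chart $(s,a^{(m)})$. We call it star $j$.
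\end{itemize}
\emph{The stars are not assumed to be balanced.} The slopes, the residues and the $b_{j,l}$ range over a Zariski open subset $T$ of an affine space over $\Q$. For $t\in T$, let $\xi(t)\in S_N$ be the configuration and $X_t$ the surface. The involution $\iota$ acts on $X_t$, and it acts trivially on $\Pic(X_t)$. We put $L_0=L$.

\begin{pro}\label{slice}
The surface $X_t$ has no nonzero vector field, and $(T,t)\to\Def(X_t,\iota)$ is an isomorphism. If a projective transformation maps $\xi(t)$ to $\xi(t')$, then $t=t'$.
\end{pro}

\begin{proof}
Such a transformation fixes three points of $L$ and preserves the lines $y=\pm x$, so it is a homothety. It preserves the normalized residue, so it is $\mathrm{id}$ or $\iota$. This proves the last assertion, and also the absence of vector fields by \S\ref{kuranishi}.

The fixed locus of $\iota$ in $S_N$ is described near $\xi(t)$ by letting each center move, in turn, in the fixed locus of $\iota$ on the preceding surface. The second center of a link is an isolated fixed point. Every other center moves on a fixed curve, on which the corresponding slope, residue or $b_{j,l}$ is a coordinate. Local coordinates on this fixed locus are therefore $t$, the position of $o$ and the three normalized parameters. The centralizer $\mathrm{GL}_2$ of $\iota$ acts on these last four quantities with finite stabilizer, so $T$ is a slice for its action. By \S\ref{kuranishi}, $\mathrm H^1(X_t,\mathrm TX_t)=\mathrm T_{\xi(t)}S_N/\mathfrak{pgl}_3$. Taking $\iota$-invariants, we see that $(T,t)\to\Def(X_t,\iota)$ induces an isomorphism of tangent spaces. Both germs are smooth.
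\end{proof}

The function $x$ defines a ruling of $X_t$ with a single singular fiber $\mathcal F=\{s=0\}$. All centers other than $o$ were smooth points of this fiber. So $\mathcal F$ is reduced, its dual graph is a tree, and the self-intersection of a component is minus the number of its neighbors. The ends of the tree are the leaves of the $r+1$ stars.

Each star determines a plane model of $X_t$. Put $y^{(l)}=xa^{(l)}$. Then (\ref{fraction}) reads $y^{(l)}=b_{j,l}\,x+1/y^{(l+1)}$, which is an automorphism of $\C\times\PP^1$. By pruning the tree we can contract all components of $\mathcal F$ except $L_j$. The coordinates $(x,y^{(m)})$ identify the result with the plane blown up at $o$: this holds in codimension one, hence everywhere. Let $\Sigma_j\subset X_t$ be the exceptional section of this model, and let $\Sigma_0$ be the exceptional curve of the original point $o$. The section $\Sigma_j$ meets $\mathcal F$ at the point of slope $\infty$ of $L_j$.

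We thus obtain $\iota$-equivariant morphisms
\[
X_t\longrightarrow Y_j,\qquad 0\leq j\leq r,
\]
onto the surfaces of the stars. The $j$-th one maps $L_j$ onto the line at infinity. It contracts $\Sigma_j$, and the components of $\mathcal F$ which do not come from $Y_j$, to points of that line other than the slopes of star $j$.

Let $\Pi_j\subset\Pic(X_t)_\Q$ be the pullback of the space $\Pi$ of star $j$. Intersection with the leaves of star $j$ is injective on $\Pi_j$ and vanishes on the other $\Pi_k$. Hence the sum of the $\Pi_j$ is direct.

\subsection{Second step: lifting conditions}\label{lifting}

For $1\leq j\leq r$, choose a regular word $g_j\in\Gamma^{(N)}$ for star $j$. Let $T_j\subset T$, $0\leq j\leq r$, be the linear locus where star $j$ is balanced.

If $j\geq1$ and $t\in T_j$, then $g_j$ is an automorphism of $Y_j$. It fixes the line at infinity pointwise, and it preserves every arc modulo $s^N$ away from the slopes. The centers of $X_t\to Y_j$ other than $o$ lie on such arcs, because $\mathcal F$ is reduced. So $g_j$ lifts to an automorphism of the family over $T_j$. It preserves $\Sigma_j$ and every component of $\mathcal F$ except the leaves of star $j$.

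Now let $t\in T_0$. In the original chart, the chain $j$ followed by the branch $i$ of star $j$ consists of the first $2m+3$ points of an arc. This arc is obtained by substituting $a^{(m)}=a_i+c_is^2$ in (\ref{fraction}). Its coefficient of $s^{2m+2}$ is an affine function of $c_i$ with invertible linear part, and its lower coefficients do not involve $c_i$. By Lemma \ref{level}, $g_0$ fixes all these points except possibly the last, and it moves the last according to
\begin{equation}\label{shift}
c_i\longmapsto c_i+u_{j,i}\,H(1,b_{j,0}),\qquad u_{j,i}\text{ a unit on }T_0 .
\end{equation}

The locus $T_0\cap\cdots\cap T_r$ is a product. The first factor is the set $K$ of weights $(\kappa_1,\ldots,\kappa_n)$ which are pairwise distinct and different from $0$ and $1$. The second factor, formed by all the other parameters, is open in an affine space. Let $V$ be its open subset where the stars $1,\ldots,r$ are transverse and
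\[
\det\big(\Theta_l(1,b_{j,0})\big)_{1\leq j,l\leq r}\neq0 .
\]
It is defined over $\Q$, and it is nonempty by Lemmas \ref{transverse} and \ref{indep}. Define the subscheme
\[
Z'=\{\kappa\in K:\ h_l(\kappa_1^\nu,\ldots,\kappa_n^\nu)=0\ \text{ for }1\leq l\leq r\}.
\]
By (\ref{H}), \emph{the functions $H(1,b_{j,0})$ generate the ideal of $Z'\times V$ in $K\times V$}. So, over the scheme $Z'\times V$, the map $g_0$ preserves the last centers, viewed as sections. Blowing up a section of a smooth family commutes with base change. We conclude:

\begin{pro}\label{lift}
The words $g_0,\ldots,g_r$ define automorphisms of the family over $Z'\times V$. They are defined over $\Q$ and commute with $\iota$. The action of $g_j$ on $\Pic(X_t)$ does not depend on $t$; it is trivial on $\Pi_j^\perp$, and no root of unity is an eigenvalue on $\Pi_j$.
\end{pro}

Replacing $g_0$ by a positive power multiplies $H$ by a positive integer. Consequently all statements of this section and of the next remain true if each $g_j$ is replaced by a positive power.

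\section{Computation of the deformation space}

Fix a complex point $t_0$ of $Z'\times V$ and put $g=g_0\cdots g_r$. By Lemma \ref{invol} and Proposition \ref{slice}, each $\widehat g_j$ acts on the smooth germ $(T,t_0)$. The isomorphisms $X_t\to X_{\widehat g_j(t)}$ commute with $\iota$. A curve of negative self-intersection is determined by its class. So whenever $g_j$ preserves a component of $\mathcal F$ or a section $\Sigma_k$, these isomorphisms map it to the corresponding curve.

\begin{pro}\label{fixed}
The fixed subspace of $\widehat g$ in $(T,t_0)$ is the germ of $Z'\times V$.
\end{pro}

The point is that the factors of $g$ cannot compensate for one another. We compare the effect on star $j$ of $g_j$ with the effect of the other factors. In the next two lemmas, $(a_i,c_i)$ and $(a_i',c_i')$ are the data of star $j$ at $t$ and at $t'$. The formulas are identities between holomorphic functions of $t$ on the smooth germ $(T,t_0)$, so they may be restricted to nonreduced subspaces.

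\begin{lem}\label{own}
Let $t'=\widehat g_j(t)$, and let $A$ be the operator $c\mapsto c\circ g_{j*}^{-1}$. There is a unit $\lambda$ such that $c'=\lambda Ac$. If $j\geq1$, there is also a unit $\mu$ such that $a_i'=\mu a_i$ for all $i$.
\end{lem}

\begin{proof}
The isomorphism $X_t\to X_{t'}$ descends to the surfaces $Y_j$ and matches the divisors of $\Omega$, so Lemma \ref{period} applies. For $j\geq1$, its restriction to $L_j$ fixes the points $0$ and $\infty$, where $L_j$ meets the rest of the chain and $\Sigma_j$.
\end{proof}

\begin{lem}\label{others}
Let $j\geq1$, let $v$ be a product of the $g_k$ with $k\neq j$, and let $t'=\widehat v(t)$. There are a unit $\lambda$ and a polynomial $Q$ of degree at most $3$, with coefficients holomorphic in $t$, such that for all $i$
\[
c_i'/a_i'^{\,2}=\lambda\,c_i/a_i^2+Q(1/a_i).
\]
\end{lem}

\begin{proof}
Contract the branches of star $j$, and then $L_j$. We obtain a smooth point with local coordinates $(s,w)$, where $w=s/a^{(m)}$. In these coordinates $\iota=-\mathrm{id}$, and the previous curve of the chain is $\{s=0\}$. The branch $i$ corresponds to the arc
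\[
w=u_is+v_is^3\pmod{s^4},\qquad u_i=1/a_i,\quad v_i=-c_i/a_i^2 .
\]
The isomorphism $X_t\to X_{t'}$ respects all the contracted curves and the curve $\{s=0\}$. It therefore induces an odd germ, holomorphic in $t$, of the form
\[
s'=p_1s+sQ_2(s,w)+\cdots,\qquad w'=p_2w+p_3s+Q_3(s,w)+\cdots .
\]
Here $p_1,p_2$ are units, $Q_k$ is homogeneous of degree $k$, and the omitted terms have degree at least $5$. Substituting the arc gives
\[
p_1u_i'=p_2u_i+p_3,\qquad p_1^3v_i'=p_2v_i+Q_3(1,u_i)-u_i'\,Q_2(1,u_i),
\]
which is the required formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fixed}]
Let $B$ be the fixed subspace and $\mathcal O_B$ its local ring. By Proposition \ref{lift}, $B$ contains the germ of $Z'\times V$.

We prove that $B\subset T_j$ by descending induction on $j$. Assume that $B\subset T_k$ for all $k>j$. Since $\widehat g_k$ is the identity on $T_k$ for $k\geq1$, the subspace $B$ is fixed by $\widehat g_0\circ\cdots\circ\widehat g_j$.

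Suppose first that $j\geq1$. Apply Lemma \ref{own}, then Lemma \ref{others} with $v=g_0\cdots g_{j-1}$, and restrict to $B$. After multiplying by $a_i^2$, we obtain
\[
c_i=\lambda(Ac)_i+\sum_{p=-1}^{2}\varepsilon_pa_i^p\qquad\text{for all }i,
\]
with $\lambda\in\mathcal O_B^\times$ and $\varepsilon_p\in\mathcal O_B$. Equivalently,
\[
\lambda(Ac-c)+(\lambda-1)c+\sum_{p=-1}^2\varepsilon_p\,(a_i^p)_i=0 .
\]
The first term lies in $W\otimes\mathcal O_B$ by (\ref{kerim}). Star $j$ is transverse at $t_0$, so by Nakayama's lemma the vectors $c$ and $(a_i^p)_i$ form a basis of a complement of $W\otimes\mathcal O_B$ in $\mathcal O_B^{25}$. Hence $Ac=c$ on $B$. By (\ref{kerim}), this means that $B\subset T_j$.

For $j=0$, Lemma \ref{own} gives $\lambda(Ac-c)+(\lambda-1)c=0$. Since $c(t_0)$ is a nonzero vector of $W'$, the same argument shows that $B\subset T_0$.

Thus $B$ is contained in $K\times V$ and is fixed by $\widehat g_0$. On $T_0$, the map $\widehat g_0$ is given by (\ref{shift}), by the uniqueness stated in \S\ref{kuranishi}. So all the functions $H(1,b_{j,0})$ vanish in $\mathcal O_B$, and $B\subset Z'\times V$.
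\end{proof}

\section{Application to the moduli of automorphisms}

We still fix $t_0$. Using Lemma \ref{neat}, we replace the $g_j$ by powers so that no element of the group they generate has eigenvalue $-1$ on $\mathrm H^1(X_{t_0},\mathrm TX_{t_0})$, or has a root of unity other than $1$ as an eigenvalue on $\Pic(X_{t_0})$. We set
\[
f=\iota\,g_0\cdots g_r,\qquad \mathcal P=\Pi_0\oplus\cdots\oplus\Pi_r .
\]
In \S\ref{curves} and \S\ref{conj}, $t$ and $t'$ are complex points of $Z'\times V$.

\subsection{Entropy and periodic curves}\label{curves}

For every class $v$,
\begin{equation}\label{telescope}
f_*v-v=\sum_{j=0}^r(g_{j*}-\mathrm{Id})\,(g_{j+1}\cdots g_r)_*v ,
\end{equation}
and the $j$-th term lies in $\Pi_j$. If $f_*v=v$, all terms vanish, so $v$ is fixed successively by $g_r,\ldots,g_0$. Hence $f_*-\mathrm{Id}$ has kernel $\mathcal P^\perp$ and image $\mathcal P$. The space $\mathcal P$ is nondegenerate by the Hodge index theorem, so no root of unity is an eigenvalue of $f_*$ on $\mathcal P$.

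By Kronecker's theorem, each irreducible factor of the characteristic polynomial of $f_*$ on $\mathcal P$ has a root of modulus greater than $1$. A Lorentz transformation has at most one such eigenvalue, counted with multiplicity. Therefore \emph{this polynomial is irreducible, and $f_t$ has positive entropy}.

\begin{lem}\label{minimal}
The irreducible curves of $X_t$ orthogonal to $\Pi_j$ are $\Sigma_j$ and the components of $\mathcal F$ other than the leaves of star $j$. Every irreducible $f_t$-periodic curve has self-intersection at most $-2$.
\end{lem}

\begin{proof}
The listed curves are orthogonal to $\Pi_j$, and the leaves of star $j$ are not. Any other curve meets the affine plane $X_t\setminus(\mathcal F\cup\Sigma_j)$. If it is orthogonal to $\delta_\Delta$, it lies in a member of the pencil of cubics of $\Delta$, so its points at infinity are among the slopes of $\Delta$. This cannot hold for all $\Delta$, since each star has two triangles with no common slope.

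The class of a periodic curve lies in $\mathcal P^\perp$. The $\Sigma_j$ are pairwise distinct, so such a curve is a component of $\mathcal F$ which is not a leaf. It has at least two neighbors in $\mathcal F$.
\end{proof}

\subsection{Conjugacy}\label{conj}

Let $O$ be the group of isometries of the lattice $\mathcal P\cap\Pic(X_t)$ which preserve the positive cone. It acts discretely on the hyperbolic space of $\mathcal P_{\mathbb R}$.

\begin{lem}\label{primitive}
After replacing $g_r$ by a sufficiently large power, the centralizer of $f_*$ in $O$ is generated by $f_*$.
\end{lem}

\begin{proof}
The centralizer acts by positive scalars on the expanding eigenline of $f_*$. This action is faithful because the characteristic polynomial is irreducible, and its image is discrete because $O$ is. So the centralizer is infinite cyclic, and it suffices to ensure that $f_*$ is not a proper power in $O$.

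Put $u=(g_0\cdots g_{r-1})_*$ and $h=g_{r*}$. The isometry $h$ is loxodromic. Let $\ell$ be its axis, $\ell^\pm$ its endpoints and $\rho$ its translation length. The endpoints are isotropic lines of $\Pi_{r,\mathbb R}$. We claim that $u\ell^+\notin\{\ell^+,\ell^-\}$. Otherwise, a vector $v$ spanning $\ell^+$ satisfies $uv-v\in\Pi_{r,\mathbb R}$. The analogue of (\ref{telescope}) for $u$ then shows that $v$ is fixed by $g_{r-1},\ldots,g_0$. This is impossible, because $\Pi_0^\perp$ is negative definite.

Fix $p\in\ell$. As $q\to\infty$, the endpoints of the axis $\ell_q$ of $uh^q$ converge to the distinct points $u\ell^+$ and $\ell^-$. So $\ell_q$ passes at bounded distance from $p$. By invariance it passes at bounded distance from $h^{-q}u^{-1}p$, and hence from $h^{-q}p$. By convexity, a segment of $\ell_q$ of length $q\rho-O(1)$ stays within a fixed distance $\rho_0$ of $\ell$.

Suppose that $uh^q=w^k$ with $w\in O$ and $k\geq2$. Then $w$ translates $\ell_q$ by at most $q\rho/2+O(1)$. So $w\ell$ stays within $2\rho_0$ of $\ell$ along a length at least $q\rho/2-O(1)$. On the other hand, the translates of $\ell$ under $O$ form a locally finite family. Those which come within $2\rho_0$ of $\ell$ fall into finitely many orbits under $h$. Apart from $\ell$ itself, they share no endpoint with $\ell$, by discreteness, so they stay within $2\rho_0$ of $\ell$ only along a bounded length. For large $q$ we get $w\ell=\ell$. Then $u\ell=\ell$, which contradicts the claim.
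\end{proof}

We make this replacement; it preserves all the earlier conditions.

\begin{pro}\label{distinct}
If $f_t$ and $f_{t'}$ are birationally conjugate, then $t=t'$.
\end{pro}

\begin{proof}
Let $\psi\colon X_t\dashrightarrow X_{t'}$ be a conjugacy. If $\psi$ is not a morphism, the last exceptional curve of its minimal resolution maps onto a curve of $X_{t'}$ of self-intersection at least $-1$. This curve is contracted by $\psi^{-1}$. The finitely many curves contracted by $\psi^{-1}$ are permuted by $f_{t'}$, which contradicts Lemma \ref{minimal}. By symmetry, $\psi$ is an isomorphism.

Identify the two Picard groups by means of the blowups. Then $\psi_*$ commutes with $f_*$, so it preserves $\mathcal P$. By Lemma \ref{primitive}, after composing $\psi$ with an iterate of $f_t$, we may assume that $\psi_*$ is the identity on $\mathcal P$.

Recall that $r\geq2$. By Lemma \ref{minimal}, $\Sigma_0$ is the only curve orthogonal to $\Pi_0$ and to no other $\Pi_k$. The leaves of star $j$ are the curves orthogonal to all the $\Pi_k$ except $\Pi_j$, and they define distinct linear forms on $\Pi_j$. The other components of $\mathcal F$ are the curves orthogonal to $\mathcal P$. Hence $\psi$ respects $\Sigma_0$ and $\mathcal F$, and it induces an automorphism of the dual tree which fixes every end. Such an automorphism is trivial. So $\psi$ descends to a projective transformation mapping $\xi(t)$ to $\xi(t')$, and Proposition \ref{slice} applies.
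\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Z$ is a closed subscheme of $\A^p$, with coordinates $x_1,\ldots,x_p$. Consider the $n=p(\nu+1)$ functions
\[
\kappa_{i,b}=x_i+b,\qquad 1\leq i\leq p,\quad 0\leq b\leq\nu .
\]
After translating the $x_i$ by integers, their values at $z$ are pairwise distinct and different from $0$ and $1$. The polynomials $(x+b)^\nu$, $0\leq b\leq\nu$, span the polynomials of degree at most $\nu$. So the map $(\kappa_{i,b}^\nu)\colon Z\to\A^n$ is a closed immersion. Let $h_1,\ldots,h_r$, with $r\geq2$, be equations of its image with integer coefficients, and carry out the construction with these polynomials.

The $\nu$-th power map is \'etale on $K$, so it induces an \'etale morphism $Z'\to Z$. The functions $\kappa_{i,b}$ give a section of it over an open subscheme $Z^\circ$ containing $z$. A section of an \'etale morphism is an open immersion. We may therefore regard $Z^\circ\times V$ as an open subscheme both of $Z'\times V$ and of $Z\times\A^k$, where $k=\dim V$.

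Choose $t_0\in\{z\}\times V(\C)$ and define $f$ as above. Since $\mathrm H^0(X_t,\mathrm TX_t)=\mathrm H^2(X_t,\mathrm TX_t)=0$, the spaces $\mathrm H^1(X_t,\mathrm TX_t)$ form a vector bundle. Let $U\subset Z^\circ\times V$ be the open subscheme where $g_*+\mathrm{Id}$ is invertible on this bundle. It is defined over $\Q$ and contains $t_0$. Assertion (i) was proved in \S\ref{curves}. Assertion (ii) follows from Lemma \ref{invol} and Propositions \ref{slice} and \ref{fixed}. Assertion (iii) is Proposition \ref{distinct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{murphy}]
Theorem \ref{main} realizes all the stated types by minimal pairs. Conversely, let $f$ be an automorphism of positive entropy of a rational surface $X$. By \cite{Na,Ha}, $X=\mathrm{Bl}_\xi\PP^2$ for some $\xi\in S_N$, and $X$ has no nonzero vector field. The relative automorphism scheme of $S_{N+1}\to S_N$ is locally of finite type over $\Q$. Its germ at $(\xi,f)$ is the inverse image of $\Def(X,f)$ under the map $(S_N,\xi)\to\Def(X)$, which is a submersion by \S\ref{kuranishi}.
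\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
For (i), choose a model of the variety over a number field and regard it as a scheme $Z$ over $\Q$. The given variety is a connected component of $Z_{\overline\Q}$. Apply Theorem \ref{main} at one of its points, and keep the part of $U_{\overline\Q}$ above it.

For (ii), take $Z=\mathrm{Spec}\,K$. Then $U$ is a nonempty open subset of an affine space over $K$. Let $(X,f)$ be the fiber at a $K$-point. The components $U_\sigma$ of $U_\C$ are indexed by the embeddings $\sigma\colon K\to\C$, and each contains the corresponding conjugate of $(X,f)$.

Suppose that a family over an irreducible variety $B$ contains the conjugate indexed by $\sigma$. Let $B_\sigma\subset B$ be the set of points whose fiber is isomorphic to a fiber over $U_\sigma$. It is the image of a scheme of isomorphisms, so it is a countable union of constructible sets. By universality it contains a nonempty Euclidean open set. By Baire's theorem it then contains a dense Zariski open set. Two sets $B_\sigma$ with this property would meet, which contradicts Theorem \ref{main} (iii).
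\end{proof}

\end{document}
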